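\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}

\title[$\GL_3$ twists of prime conductor]{Twists of $\GL_3$ $L$-functions by characters of prime conductor at the central point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_3$ over $\mathbb{Q}$. We prove that $L(\frac12,\pi\otimes\chi)\neq 0$ for a positive proportion of the Dirichlet characters $\chi$ whose conductor is a prime in $(Q,2Q]$. The proportion does not depend on $\pi$, and the Ramanujan conjecture is not assumed. We also show that all but $O(Q^{1-c})$ of these primes occur as the conductor of a non-vanishing twist.
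\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

Many arithmetic constructions depend on knowing that an automorphic $L$-function has a character twist which is non-zero at the central point. Such twists are needed, for example, in the construction of $p$-adic $L$-functions and in work on the Bloch--Kato conjecture; see the introduction of \cite{RY}. One expects that almost all twists by primitive Dirichlet characters have this property, but what can be proved weakens quickly as the degree grows.

In degrees one and two it is possible to work with a single large prime modulus. Iwaniec and Sarnak \cite{IS} showed that at least a third of the Dirichlet $L$-functions are asymptotically non-zero at $s=\frac12$. For $\GL_2$, Rohrlich \cite{Ro} produced infinitely many non-vanishing twists. Blomer, Fouvry, Kowalski, Michel, Mili\'cevi\'c, and Sawin \cite{BFKMMS} obtained a positive proportion for every large prime modulus.

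In higher degree one usually averages over the modulus as well. Barthel and Ramakrishnan \cite{BR} treated $\GL_n$ at points sufficiently far from the critical line. Luo \cite{Luo} reached the central point for $\GL_3$. His moduli are products of two primes, and this factorization provides cancellation in the hyper-Kloosterman sums that come from the root number. Blomer and Li \cite{BL} recently evaluated the $\GL_3$ first moment, with a power saving, on average over all moduli. Radziwi\l\l\ and Yang \cite{RY} reached $\GL_4$ by means of specially factored moduli, and mixed moments for $\GL_3$ and $\GL_1$ were computed by Li, Li, and Lin \cite{LLL} and by Ghosh and Mitra \cite{GM}. Second moments of $\GL_3$ twists, averaged over all moduli, are accessible through the asymptotic large sieve of Conrey, Iwaniec, and Soundararajan \cite{CIS}. Conrey, Kwan, Lin, and Turnage-Butterbaugh \cite{CKLT} have given a version of this method that needs no unproved progress towards the Ramanujan conjecture.

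These methods do not apply when the conductor is required to be prime. For a prime modulus $q$, the standard estimates for the two halves of the approximate functional equation both stop just short of the central point. Under hypotheses of Ramanujan type one can gain a small power of $\log q$ in such situations, because the coefficients are small on average (compare \cite{EMS,JL}), but this leaves no room for a mollifier whose length is a power of $q$. For forms of level one, Kowalski, Lin, Michel, and Sawin \cite{KLMS} proved unconditionally that the mean of the central values modulo a prime $q$ is $O(q^{2/9+\varepsilon})$. To our knowledge, no positive proportion result for prime conductors has appeared for any cusp form on $\GL_3$.

We prove such a result for every cusp form. Let $\pi$ be an irreducible unitary cuspidal automorphic representation of $\GL_3(\mathbb{A}_\mathbb{Q})$, and fix $\mathfrak{a}\in\{0,1\}$. For a prime $q$, let $\cN(q)$ be the number of primitive characters $\chi$ modulo $q$ such that
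\[
\chi(-1)=(-1)^{\mathfrak a}\qquad\text{and}\qquad |L(\tfrac12,\pi\otimes\chi)|\geq \frac{1}{\log q}.
\]

\begin{thm}\label{thm:main}
There is an absolute constant $c_0>0$ such that, for all $Q\geq Q_0(\pi)$,
\[
\sum_{\substack{Q<q\leq 2Q\\ q\ \mathrm{prime}}}\cN(q)\ \geq\ c_0\sum_{\substack{Q<q\leq 2Q\\ q\ \mathrm{prime}}}q .
\]
\end{thm}

No restriction is placed on the level, the central character, or the archimedean component of $\pi$. In particular, on replacing $\pi$ by $\pi\otimes|\det|^{it}$ we obtain the same statement at any fixed point of the critical line.

Theorem \ref{thm:main} is a consequence of a more precise result, which describes how the non-vanishing twists are distributed among the primes.

\begin{thm}\label{thm:dist}
There are absolute constants $C,c>0$ with the following property. If $Q\geq Q_0(\pi)$ and $t\geq 0$, then
\[
\#\{Q<q\leq 2Q:\ q\ \mathrm{prime},\ \cN(q)\leq tq\}\ \leq\ Ct\,\frac{Q}{\log Q}+Q^{1-c}.
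\]
\end{thm}

Thus, for $99\%$ of the primes, a fixed positive proportion of the twists are non-zero. The case $t=0$ shows that at most $Q^{1-c}$ primes in $(Q,2Q]$ carry no non-vanishing twist.

The proofs use mollified moments. In the second moment we replace the primes by an upper bound sieve, a device used by Baluyot and Pratt \cite{BP} for quadratic characters of prime conductor. We then switch to the complementary divisor, as in \cite{CIS}. The main new point concerns the first moment. We prove no cancellation from the root number in the critical range. Instead, we construct a mollifier for which the terms in that range have small mean square, so that they can be discarded. This is reminiscent of the ``better than square-root cancellation'' found by Harper \cite{Ha}, although our argument uses only second moments.

The method has some limitations. The constant $c_0$ is small, and we have not tried to compute it. We cannot remove the exceptional primes in Theorem \ref{thm:dist}. The construction also does not reach $\GL_4$, where the ranges covered by the two standard estimates are separated by a full power of $q$.

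The paper is organized as follows. Section \ref{sec:notation} fixes notation, and Section \ref{sec:outline} describes the argument informally. Section \ref{sec:lemmas} collects the results that we quote and derives some consequences of them. In Section \ref{sec:mean} we prove mean value estimates over prime moduli. Sections \ref{sec:first} and \ref{sec:second} treat the two mollified moments, and Section \ref{sec:finish} completes the proofs of both theorems.

\section{Notation and conventions}\label{sec:notation}

We write $N$ for the conductor of $\pi$, and
\[
L(s,\pi)=\sum_{n\geq1}\frac{\lambda(n)}{n^s}=\prod_p\prod_{i=1}^3\Big(1-\frac{\alpha_i(p)}{p^s}\Big)^{-1},\qquad
\frac{1}{L(s,\pi)}=\sum_{m\geq1}\frac{\mu_\pi(m)}{m^s}.
\]
The letter $p$ denotes a prime, $d_k$ is the $k$-fold divisor function, $e(x)=\exp(2\pi i x)$, and $\tau(\chi)$ is the Gauss sum. The notation $n\mid k^\infty$ means that every prime factor of $n$ divides $k$.

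The parameter $Q$ is large, $\cQ$ is the set of primes in $(Q,2Q]$, and
\[
\cL=\log Q,\qquad \eta=\tfrac{1}{100}.
\]
We assume $Q>N$, so that no $q\in\cQ$ divides $N$. For a function $f$ of characters we put
\[
\E_q f=\frac{2}{q-1}\sum_{\substack{\chi\ (\mathrm{mod}\ q)\ \mathrm{primitive}\\ \chi(-1)=(-1)^{\mathfrak a}}}f(\chi),\qquad
\langle f\rangle=\frac{1}{|\cQ|}\sum_{q\in\cQ}\E_q f .
\]
Note that $\E_q1\leq1$.

The letter $\varepsilon$ denotes a small positive number, not always the same. Implied constants and terms $o(1)$ may depend on $\pi$, on $\varepsilon$, on fixed test functions, and on the integer $J$ introduced below. Constants written $C_1,C_2,\dots$ never depend on $\pi$ or $Q$.

For a smooth function $w$ of one or two variables, $\|w\|$ is the largest supremum of the absolute value of a partial derivative of order at most $20$. For dyadic decompositions we fix a smooth function $\omega$, supported in $[\frac12,2]$, with $\sum_{Y=1,2,4,\dots}\omega(n/Y)=1$ for $n\geq1$. We also fix a smooth even function $H$, supported in $[-2,2]$, with $0\leq H\leq1$ and $H=1$ on $[-1,1]$.

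\section{Outline of the proof of Theorem \ref{thm:main}}\label{sec:outline}

Let $J$ be a fixed positive integer, and put $\delta_j=2^{-j}\eta$. Our mollifier is
\begin{equation}\label{eq:mollifier}
M(\chi)=\frac1J\sum_{j=1}^JM_{\delta_j}(\chi),\qquad
M_\delta(\chi)=\sum_{m\geq1}\frac{\mu_\pi(m)\chi(m)}{\sqrt m}H\Big(\frac{\log m}{\delta\cL}\Big).
\end{equation}
It has length at most $Q^\eta$. For $q\in\cQ$ we consider
\[
S_1(q)=\E_q\big[L(\tfrac12,\pi\otimes\chi)M(\chi)\big],\qquad
S_2(q)=\E_q\big|L(\tfrac12,\pi\otimes\chi)M(\chi)\big|^2 .
\]
By the Cauchy--Schwarz inequality, it suffices to show that $S_1(q)$ is close to $1$ for most $q$ and that $S_2(q)$ is bounded on average. The rest of this section is informal and is not used later.

Consider the terms of the mollifier with $m\approx Q^x$. The conductor of $\pi\otimes\chi$ has size $Q^3$, so
\[
L(\tfrac12,\pi\otimes\chi)\approx\sum_{n\leq Q^{3-y}}\frac{\lambda(n)\chi(n)}{\sqrt n}+W(\chi)\sum_{n\leq Q^{y}}\frac{\overline{\lambda(n)\chi(n)}}{\sqrt n},
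\]
where $W(\chi)$ is the root number and $y$ is at our disposal. The first sum leads to the congruence $mn\equiv\pm1\pmod q$. Its solutions other than $m=n=1$ are negligible on average over $q$ provided that $y>1+x$. In the second sum, Deligne's bound disposes of the terms with $n\leq Q^{1-x-\varepsilon}$. We are left with the terms $m\approx Q^x$, $n\approx Q^y$ of the second sum for which $(x,y)$ lies in the wedge $|y-1|\leq x$.

We cover the wedge by a smooth weight $w(x,y)$ and use only $|W(\chi)|=1$. The resulting Dirichlet polynomial has length about $Q$, which is short for a family of size about $Q^2$. Its mean square turns out to be governed by
\begin{equation}\label{eq:energy}
I(w)=\int_0^\infty\!\!\int_0^\infty\Big|\frac{\partial w}{\partial x}+\frac{\partial w}{\partial y}\Big|^2\,dx\,dy .
\end{equation}
Since the mollifier has first coefficient $1$, we must have $w=1$ near the vertex $(0,1)$ of the wedge. This does not prevent $I(w)$ from being small, because a point in the plane has capacity zero. Indeed, $I(w)$ is invariant under dilations about the vertex, and the average of $J$ dilates with disjointly supported gradients has $I(w)\ll1/J$. This is the reason for the average in \eqref{eq:mollifier}.

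In the second moment the polynomials have length about $Q^{3/2}$. Here the classical large sieve would lose a factor $\log Q$, and Wolke's large sieve for prime moduli \cite{Wo} would lose a factor $\log\log Q$. We can afford neither loss. We therefore extend the mean square modulo $q$ to a non-negative quantity defined for all integers $q$, and insert sieve weights. In the off-diagonal terms the complementary divisor of $q$ has size at most about $Q^{1/2}$, and the coefficients $\lambda(n)$ exhibit enough cancellation in progressions to such moduli.

\section{Lemmata}\label{sec:lemmas}

We use the following known results.

\smallskip
\noindent\textbf{(F1)} The gamma factor of $\pi$ is $\gamma(s)=\prod_{i=1}^3\Gamma_{\mathbb R}(s+\kappa_i)$. We have $\operatorname{Re}\kappa_i\geq-\frac25$, and $|\alpha_i(p)|\leq p^{2/5}$ for every $p$ \cite{LRS,MS}. For $p\nmid N$, unitarity implies that the multiset $\{\alpha_i(p)\}$ is stable under $\alpha\mapsto1/\overline\alpha$.

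\smallskip
\noindent\textbf{(F2)} The function $L(s,\pi)$ is entire and has polynomial growth in vertical strips. The function $\Lambda(s)=N^{s/2}\gamma(s)L(s,\pi)$ is entire, and it equals $\overline{\Lambda(1-\overline s)}$ times a root number of modulus one \cite{GJ}. If $\psi$ is primitive modulo $r$, then (F1) and the preceding statements also apply to $\pi\otimes\psi$. Its conductor is at most $Nr^3$ \cite{BH}, its gamma factor depends only on $\pi$ and $\psi(-1)$, and its parameters at $p\nmid N$ are $\psi(p)\alpha_i(p)$.

\smallskip
\noindent\textbf{(F3)} If $\chi$ is primitive modulo a prime $q\nmid N$, then $\pi\otimes\chi$ has coefficients $\lambda(n)\chi(n)$ and conductor $Nq^3$. Its root number is $\chi(N)\tau(\chi)^3q^{-3/2}$ times a number of modulus one that depends only on $\pi$, $q$, and $\chi(-1)$ \cite{BR}.

\smallskip
\noindent\textbf{(F4)} The series
\[
R(s)=\sum_{p\nmid N}\sum_{k\geq1}\frac{|\alpha_1(p)^k+\alpha_2(p)^k+\alpha_3(p)^k|^2}{kp^{ks}}
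\]
converges for $\operatorname{Re}s>1$. The partial Rankin--Selberg $L$-function $\exp R(s)$ is meromorphic near $s=1$ and has a simple pole there \cite{JS,JPSS}.

\smallskip
\noindent\textbf{(F5)} For a prime $q\nmid a$, the sum $\mathrm{Kl}(a)=\sum_{xyz\equiv a\,(q)}e((x+y+z)/q)$ satisfies $|\mathrm{Kl}(a)|\leq3q$ \cite{De}.

\smallskip
\noindent\textbf{(F6)} For $r,T,X\geq1$ and complex numbers $a_n$ we have \cite{Ga}
\[
\sum_{\psi\ (\mathrm{mod}\ r)}\int_{-T}^T\Big|\sum_{n\leq X}a_n\psi(n)n^{-it}\Big|^2dt\ll(rT+X)\sum_{n\leq X}|a_n|^2 .
\]

\smallskip
Put $\beta_p=\max(1,|\alpha_1(p)|,|\alpha_2(p)|,|\alpha_3(p)|)$. Then
\begin{equation}\label{eq:local}
|\lambda(p^k)|,\ |\mu_\pi(p^k)|\leq d_3(p^k)\beta_p^k,\qquad \beta_p^2/p\leq p^{-1/5}.
\end{equation}
In particular $\mu_\pi(m)\ll\sqrt m$. The first lemma takes the place of the Ramanujan conjecture.

\begin{lem}\label{lem:RS}
\begin{enumerate}
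\item For $\sigma>1$ the series $\sum_p\beta_p^2p^{-\sigma}$ and $\sum_n(|\lambda(n)|^2+|\mu_\pi(n)|^2)n^{-\sigma}$ converge. So does $\sum_p\beta_p^4p^{-2}$.
\item Let $\Theta(s)=\sum_p|\lambda(p)|^2p^{-1-s}$. There is a constant $c_\pi\neq0$ such that $\exp\Theta(s)=c_\pi s^{-1}(1+O(|s|))$ as $s\to0$ with $\operatorname{Re}s>0$.
\item We have $\sum_{m\leq Q}|\mu_\pi(m)|^2/m\ll\cL$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p\nmid N$. By (F1), as many of the three parameters lie outside the unit circle as inside it, so at most one lies outside. Hence $\beta_p\leq|\lambda(p)|+2$, and the first series converges by (F4). By \eqref{eq:local}, the series for $|\lambda|^2$ and $|\mu_\pi|^2$ have Euler factors $1+O(\beta_p^2p^{-\sigma})$, and $\beta_p^4p^{-2}\leq\beta_p^2p^{-6/5}$. This proves (1).

If $\sigma=\operatorname{Re}s>\frac9{10}$, the terms of $R(s)$ with $k\geq2$ are dominated by a multiple of $\sum_p\beta_p^2p^{4/5-2\sigma}$, which converges. Thus $\Theta(s)-R(1+s)$ extends holomorphically to a neighborhood of $0$, and (2) follows from (F4). Finally, the sum in (3) is
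\[
\ll\prod_p\Big(1+\frac{|\lambda(p)|^2}{p^{1+1/\cL}}+O\Big(\frac{\beta_p^4}{p^2}\Big)\Big)\ll\exp\Theta(1/\cL)\ll\cL.\qedhere
\]
\end{proof}

By part (1) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:l1}
\sum_{n\leq X}\frac{|\lambda(n)|+|\mu_\pi(n)|}{\sqrt n}\ll X^{1/2+\varepsilon}.
\end{equation}

The next estimate is standard. We include the proof because $r$ and $N$ need not be coprime.

\begin{lem}\label{lem:hybrid}
For $r,T\geq1$,
\[
\sum_{\substack{\psi\ (\mathrm{mod}\ r)\\ \psi\ \mathrm{primitive}}}\int_{-T}^T|L(\tfrac12+it,\pi\otimes\psi)|^2\,dt\ll(rT)^{3/2+\varepsilon}.
\]
\end{lem}

\begin{proof}
Let $a_\psi(n)$, $N_\psi$, and $\gamma_\psi$ be the coefficients, conductor, and gamma factor of $\pi\otimes\psi$. The approximate functional equation \cite[Theorem 5.3]{IK} writes $L(\frac12+it,\pi\otimes\psi)$ as a sum of two terms of equal modulus. One of them is
\[
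\sum_{n\geq1}\frac{a_\psi(n)}{n^{1/2+it}}\cdot\frac{1}{2\pi i}\int_{(\sigma)}N_\psi^{u/2}\,\frac{\gamma_\psi(\frac12+it+u)}{\gamma_\psi(\frac12+it)}\,n^{-u}e^{u^2}\frac{du}{u},
\]
where $\sigma>0$ is arbitrary. For $|t|\leq T$, Stirling's formula shows that the product of the first two factors of the integrand is $\ll_\sigma(rT)^{3\sigma/2}e^{O(|u|)}$. Let $X=(rT)^{3/2+\varepsilon}$. We take $\sigma$ large for $n>X$ and $\sigma=\varepsilon$ for $n\leq X$, and obtain
\[
L(\tfrac12+it,\pi\otimes\psi)\ll1+(rT)^{2\varepsilon}\int_{\mathbb R}e^{-v^2/2}\Big|\sum_{n\leq X}\frac{a_\psi(n)}{n^{1/2+\varepsilon+iv+it}}\Big|\,dv .
\]
Write $n=n_0n_1$ with $n_0\mid N^\infty$ and $(n_1,N)=1$. Then $a_\psi(n)=a_\psi(n_0)\lambda(n_1)\psi(n_1)$, and $|a_\psi(n_0)|n_0^{-1/2}\leq d_3(n_0)n_0^{-1/10}$. This last bound is independent of $\psi$ and summable over $n_0\mid N^\infty$. The lemma follows from Minkowski's inequality, on applying (F6) and Lemma \ref{lem:RS}(1) to the sum over $n_1$.
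\end{proof}

We deduce two estimates that express the cancellation in the coefficients $\lambda(n)$.

\begin{lem}\label{lem:AP}
Let $k\geq1$ be an integer, and let $Y>0$ and $T\geq1$. Let $V$ be smooth and supported in $[\frac12,2]$, with $|V|\leq1$ and $|V'|\leq T$. Then
\[
\sum_{b\ (\mathrm{mod}\ k)}\Big|\sum_{n\equiv b\ (\mathrm{mod}\ k)}\frac{\lambda(n)}{\sqrt n}V\Big(\frac nY\Big)\Big|^2\ll k^{1/2+\varepsilon}T^{3/2+\varepsilon}.
\]
\end{lem}

\begin{proof}
Write $n=n_0n_1$ with $n_0\mid(kN)^\infty$ and $(n_1,kN)=1$. By (F1),
\[
\sum_{n_0\mid(kN)^\infty}\frac{|\lambda(n_0)|}{\sqrt{n_0}}\leq\prod_{p\mid kN}(1-p^{-1/10})^{-3}\ll k^\varepsilon .
\]
By Minkowski's inequality we may therefore fix $n_0$. The class of $n$ modulo $k$ then determines, and is determined by, the class of $n_1$ modulo $k'=k/(k,n_0)$. By orthogonality it suffices to bound
\begin{equation}\label{eq:APchar}
\frac1{\varphi(k')}\sum_{\psi\ (\mathrm{mod}\ k')}\Big|\sum_{(n_1,kN)=1}\frac{\lambda(n_1)\psi(n_1)}{\sqrt{n_1}}V\Big(\frac{n_0n_1}{Y}\Big)\Big|^2 .
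\end{equation}
Let $\psi^*$ be the primitive character inducing $\psi$, and let $\widetilde V$ be the Mellin transform of $V$. Since $L(s,\pi\otimes\psi^*)$ is entire, the inner sum equals
\[
\frac1{2\pi}\int_{\mathbb R}L^{(kN)}(\tfrac12+it,\pi\otimes\psi^*)\,\widetilde V(it)\,(Y/n_0)^{it}\,dt .
\]
Here the Euler factors at $p\mid kN$ have been removed. Each removal multiplies the $L$-function by a factor of modulus at most $8$. Plancherel's theorem gives $\int|\widetilde V(it)|^2(1+t^2/T^2)\,dt\ll1$. Hence \eqref{eq:APchar} is
\[
\ll\frac{k^\varepsilon}{\varphi(k')}\sum_{\psi\ (\mathrm{mod}\ k')}\int_{\mathbb R}\frac{|L(\frac12+it,\pi\otimes\psi^*)|^2}{1+t^2/T^2}\,dt .
\]
We split the range $|t|>T$ dyadically and apply Lemma \ref{lem:hybrid} for each $r\mid k'$. This gives $O(k^\varepsilon(k')^{1/2}T^{3/2+\varepsilon})$, as required.
\end{proof}

\begin{lem}\label{lem:additive}
Let $0<y_1\leq2$, and let $v$ be a smooth function with $v(y)=0$ for $y\geq y_1$. Uniformly for real $\theta$,
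\[
\sum_{n\geq1}\frac{\lambda(n)}{\sqrt n}\,v\Big(\frac{\log n}{\cL}\Big)e(n\theta)\ll\|v\|\,Q^{3y_1/8+\varepsilon}.
\]
\end{lem}

\begin{proof}
Insert a dyadic weight $\omega(n/Y)$, where $1\leq Y\leq2Q^{y_1}$. By Dirichlet's theorem, $\theta=a/k+\theta'$ with $k\leq\sqrt Y$ and $|\theta'|\leq1/(k\sqrt Y)$. We split $n$ into classes modulo $k$, use the Cauchy--Schwarz inequality, and apply Lemma \ref{lem:AP} with $T\asymp\sqrt Y/k$. The square of the modulus of the dyadic sum is then $\ll\|v\|^2(kT)^{3/2+\varepsilon}\ll\|v\|^2Y^{3/4+\varepsilon}$.
\end{proof}

For forms of level one, Miller \cite{Mi} obtained the better exponent $\frac14$ in place of $\frac38$.

We now give an approximate functional equation in which the dual sum has a weight of our choosing. For a function $v$ that vanishes for large arguments, put
\[
B_v(\chi)=\sum_{n\geq1}\frac{\lambda(n)\chi(n)}{\sqrt n}\,v\Big(\frac{\log n}{\cL}\Big).
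\]
Let $\gamma_{\mathfrak a}$ be the gamma factor of the twists of $\pi$ of parity $\mathfrak a$, let $\overline\gamma_{\mathfrak a}(s)=\overline{\gamma_{\mathfrak a}(\overline s)}$, and set
\[
X(s)=\frac{\gamma_{\mathfrak a}(\frac12+s)\,\overline\gamma_{\mathfrak a}(\frac12)}{\overline\gamma_{\mathfrak a}(\frac12-s)\,\gamma_{\mathfrak a}(\frac12)} .
\]
Then $X(0)=1$, and $X$ is holomorphic for $\operatorname{Re}s>-\frac1{10}$ by (F1). Stirling's formula gives $X(s)\ll(1+|s|)^{3\operatorname{Re}s}$ in any fixed closed vertical strip in this half-plane.

\begin{lem}\label{lem:AFE}
Let $0<y_0<y_1<2$. Let $G$ be a fixed smooth real function with $G=1$ on $(-\infty,y_0]$ and $G=0$ on $[y_1,\infty)$, and put $G^\sharp(s)=-\int G'(y)Q^{-sy}\,dy$. If $q\in\cQ$ and $\chi$ is primitive modulo $q$ of parity $\mathfrak a$, then
\[
L(\tfrac12,\pi\otimes\chi)=A_G(\chi)+W(\chi)\overline{B_G(\chi)},\qquad
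A_G(\chi)=\sum_{n\geq1}\frac{\lambda(n)\chi(n)}{\sqrt n}V_q(n).
\]
Here $W(\chi)$ is the root number of $\pi\otimes\chi$ multiplied by $\overline\gamma_{\mathfrak a}(\frac12)/\gamma_{\mathfrak a}(\frac12)$, so that $|W(\chi)|=1$, and
\begin{equation}\label{eq:V}
V_q(n)=\frac1{2\pi i}\int_{(\sigma)}\Big(\frac{Nq^3}{n}\Big)^sX(s)G^\sharp(s)\frac{ds}{s}\qquad(\sigma>0).
\end{equation}
For every fixed $\sigma>0$ we have
\begin{equation}\label{eq:Vbounds}
V_q(n)\ll_\sigma(Q^{3-y_0}/n)^\sigma,\qquad V_q(1)=1+O(Q^{-1/20}).
\end{equation}
\end{lem}

\begin{proof}
The function $G^\sharp$ is entire and $G^\sharp(0)=1$. On the line $\operatorname{Re}s=\sigma$, integration by parts gives
\[
G^\sharp(s)\ll_{j}\max(Q^{-\sigma y_0},Q^{-\sigma y_1})(1+|s|)^{-j}
\]
for every $j$. Write $L(s)=L(s,\pi\otimes\chi)$ and $\overline L(s)=\overline{L(\overline s)}$. The Mellin transform of $t\mapsto G(\log t/\cL)$ is $G^\sharp(-s)/s$. Therefore
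\begin{align*}
\overline{B_G(\chi)}&=\frac1{2\pi i}\int_{(2)}\overline L(\tfrac12+s)G^\sharp(-s)\frac{ds}s\\
&=\overline L(\tfrac12)-\frac1{2\pi i}\int_{(2)}\overline L(\tfrac12-s)G^\sharp(s)\frac{ds}s,
\end{align*}
where we have moved the contour to $\operatorname{Re}s=-2$ and replaced $s$ by $-s$. The functional equation reads
\[
W(\chi)\overline L(\tfrac12-s)=(Nq^3)^sX(s)L(\tfrac12+s).
\]
Multiplying by $W(\chi)$ and expanding $L(\frac12+s)$ proves the identity. The first bound in \eqref{eq:Vbounds} follows by estimating \eqref{eq:V} trivially. For the second, move the contour to $\operatorname{Re}s=-\frac1{20}$.
\end{proof}

\begin{lem}\label{lem:orth}
Let $q\in\cQ$. For every integer $a$,
\[
\E_q[\chi(a)]=\mathbf 1_{a\equiv1\,(q)}+(-1)^{\mathfrak a}\mathbf 1_{a\equiv-1\,(q)}+O(1/q).
\]
If $q\nmid mn$, then $\E_q[W(\chi)\chi(m)\overline\chi(n)]\ll q^{-1/2}$.
\end{lem}

\begin{proof}
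Both statements follow from orthogonality, with the principal character accounting for an error $O(1/q)$. For the second we use (F3), (F5), and the identity
\[
\E_q[\chi(a)\tau(\chi)^3]=\mathrm{Kl}(\overline a)+(-1)^{\mathfrak a}\mathrm{Kl}(-\overline a)+O(1/q),
\]
in which $q\nmid a$ and $\overline a$ is the inverse of $a$ modulo $q$.
\end{proof}

\section{Mean values and sieve estimates}\label{sec:mean}

Let $\mathcal W$ be the space of smooth functions $w:\mathbb R^2\to\mathbb C$ supported in $[-\eta,\eta]\times[-1,\frac32+\eta]$. For $w\in\mathcal W$ define
\begin{gather*}
c(m,n)=\frac{\overline{\mu_\pi(m)}\lambda(n)}{\sqrt{mn}}\,w\Big(\frac{\log m}{\cL},\frac{\log n}{\cL}\Big),\\
P_w(\chi)=\sum_{m,n\geq1}c(m,n)\overline\chi(m)\chi(n).
\end{gather*}
Only $m\leq Q^\eta$ and $n\leq Q^{3/2+\eta}$ occur. All estimates in this section are uniform in $w$.

Given two pairs $(m,n)$ and $(m',n')$, we write
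\[
g=\gcd(m,n),\qquad g'=\gcd(m',n'),\qquad \Delta=\frac{nm'-n'm}{gg'}.
\]
For \emph{every} positive integer $q$ we then define
\[
\Sigma(q)=\sum_{\substack{m,n,m',n'\\ q\mid\Delta}}c(m,n)\overline{c(m',n')}.
\]
We denote the contribution of the terms with $\Delta=0$ by $D(w)$. It does not depend on $q$, and it is non-negative, since it equals $\sum_r|\sum_{n/m=r}c(m,n)|^2$, where $r$ runs over the positive rationals.

\begin{lem}\label{lem:positive}
We have $\Sigma(q)\geq0$ for every $q\geq1$. For $q\in\cQ$ we have $\E_q|P_w|^2\leq2\Sigma(q)$.
\end{lem}

\begin{proof}
Let $n/m=u/v$ and $n'/m'=u'/v'$ in lowest terms, so that $\Delta=uv'-u'v$. Choose integers $a,b$ with $au+bv=1$, and put $t=au'+bv'$. If $q\mid\Delta$, then $(u',v')\equiv t(u,v)\pmod q$. Conversely, such a congruence for any integer $t$ implies $q\mid\Delta$. Hence the reflexive and symmetric relation $q\mid\Delta$ is also transitive. It follows that $\Sigma(q)$ is the sum of $|\sum c(m,n)|^2$ over the equivalence classes.

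If $q\in\cQ$, then $q\nmid mm'$, so $q\mid\Delta$ if and only if $q\mid nm'-n'm$. Extending the sum to all characters modulo $q$, we get
\[
\E_q|P_w|^2\leq2\sum_{a=1}^{q-1}\Big|\sum_{n\equiv am\ (\mathrm{mod}\ q)}c(m,n)\Big|^2\leq2\Sigma(q).\qedhere
\]
\end{proof}

\subsection{The diagonal}

We evaluate $D(w)$ by expressing the smooth weight as a Fourier integral, as is done for sieve weights in \cite{Po} and for mollifiers in \cite{BP}.

\begin{prop}\label{prop:diagonal}
For $w\in\mathcal W$ we have $D(w)=I(w)+o(\|w\|^2)$ as $Q\to\infty$, where $I(w)$ is given by \eqref{eq:energy}.
\end{prop}

\begin{proof}
Fourier inversion applied to $e^{x+y}w(x,y)$ gives
\begin{equation}\label{eq:fourier}
w(x,y)=\iint\widehat w(\xi_1,\xi_2)e^{-(1+i\xi_1)x-(1+i\xi_2)y}\,d\xi_1\,d\xi_2,
\end{equation}
with $\widehat w(\xi_1,\xi_2)\ll\|w\|(1+|\xi_1|+|\xi_2|)^{-20}$. For $\xi\in\mathbb R^4$ put
\[
a=\frac{1+i\xi_1}{\cL},\quad b=\frac{1+i\xi_2}{\cL},\quad a'=\frac{1-i\xi_3}{\cL},\quad b'=\frac{1-i\xi_4}{\cL}.
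\]
Then
\begin{equation}\label{eq:Dint}
D(w)=\int_{\mathbb R^4}\widehat w(\xi_1,\xi_2)\overline{\widehat w(\xi_3,\xi_4)}\,Z\,d\xi,
\end{equation}
where
\[
Z=\sum_{nm'=n'm}\frac{\lambda(n)\mu_\pi(m')\overline{\lambda(n')\mu_\pi(m)}}{m^{1/2+a}\,n^{1/2+b}\,(m')^{1/2+a'}(n')^{1/2+b'}} .
\]
This series converges absolutely by \eqref{eq:local} and Lemma \ref{lem:RS}(1), and it is an Euler product $\prod_pZ_p$. Since $\mu_\pi(p)=-\lambda(p)$, we have
\[
Z_p=1+z_p+O(\beta_p^4/p^2),\qquad z_p=\frac{|\lambda(p)|^2}{p}(p^{-b}-p^{-a'})(p^{-b'}-p^{-a}).
\]
This holds uniformly for all complex $a,b,a',b'$ with non-negative real parts. In that region $z_p\ll\beta_p^2/p\ll1$, so $Z_pe^{-z_p}=1+O(\beta_p^4/p^2)$. Consequently $\prod_pZ_pe^{-z_p}$ is bounded and continuous there. When all four variables vanish, every factor equals $1$, because $\lambda$ and $\mu_\pi$ are Dirichlet inverses. Moreover,
\[
\sum_pz_p=\Theta(a+a')+\Theta(b+b')-\Theta(a+b)-\Theta(a'+b').
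\]
Lemma \ref{lem:RS}(2) now shows that, uniformly for $|\xi|\leq\sqrt\cL$,
\[
Z=(1+o(1))Z_0,\qquad Z_0=\frac{(a+b)(a'+b')}{(a+a')(b+b')}.
\]
For all $\xi$ we have $Z\ll\exp(4\Theta(2/\cL))\ll\cL^4$ and $Z_0\ll(1+|\xi|)^2$. By the decay of $\widehat w$, we may therefore replace $Z$ by $Z_0$ in \eqref{eq:Dint} with an error $o(\|w\|^2)$. Finally,
\[
Z_0=\cL^2(a+b)(a'+b')\int_0^\infty\!\!\int_0^\infty e^{-\cL(a+a')x-\cL(b+b')y}\,dx\,dy .
\]
We insert this into \eqref{eq:Dint} and integrate over $\xi$ first. On differentiating \eqref{eq:fourier}, we see that the result is $I(w)$.
\end{proof}

\subsection{Short polynomials}

When $n$ is not much larger than $Q$, the off-diagonal terms are small for almost every individual prime.

\begin{prop}\label{prop:short}
If $w\in\mathcal W$ vanishes for $y\geq1+3\eta$, then
\[
\sum_{q\in\cQ}|\Sigma(q)-D(w)|\ll\|w\|^2Q^{19/20}.
\]
\end{prop}

\begin{proof}
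For fixed $m,m'$ and an integer $\ell$, let
\[
r_{m,m'}(\ell)=\sum_{nm'-n'm=\ell}c(m,n)\overline{c(m',n')}.
\]
This vanishes unless $|\ell|\leq Q^{1+4\eta}$, and a non-zero $\ell$ in this range has at most one prime factor in $\cQ$. The sum to be estimated is therefore at most $\sum_{m,m'}\sum_\ell|r_{m,m'}(\ell)|$.

Put $U_m(\theta)=\sum_nc(m,n)e(n\theta)$. Then the numbers $r_{m,m'}(\ell)$ are the Fourier coefficients of $U_m(m'\theta)\overline{U_{m'}(m\theta)}$. By Parseval's identity and Lemmas \ref{lem:additive} and \ref{lem:RS}(1),
\[
\sum_\ell|r_{m,m'}(\ell)|^2\leq\sup_\theta|U_m(\theta)|^2\sum_n|c(m',n)|^2\ll\|w\|^4Q^{3(1+3\eta)/4+\varepsilon}.
\]
We apply the Cauchy--Schwarz inequality in $\ell$ and sum over $m,m'\leq Q^\eta$. The resulting exponent of $Q$ is
\[
2\eta+\tfrac12(1+4\eta)+\tfrac38(1+3\eta)+\varepsilon<\tfrac{19}{20}.\qedhere
\]
\end{proof}

\subsection{Long polynomials: sieving the modulus}

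For general $w$ we obtain an upper bound of the correct order on average over the primes.

\begin{prop}\label{prop:sieve}
There is an absolute constant $C_1$ such that, for $w\in\mathcal W$,
\[
\langle|P_w|^2\rangle\leq C_1D(w)+O(\|w\|^2Q^{-1/10}).
\]
\end{prop}

\begin{proof}
The Selberg sieve \cite[Chapter 6]{IK} provides real numbers $\rho_d$, supported on $d\leq Q^\eta$, with $\rho_1=1$ and $|\rho_d|\leq d_3(d)$, such that
\[
\nu(q):=\sum_{d\mid q}\rho_d\geq0,\qquad\sum_{q\leq3Q}\nu(q)\leq\frac{6Q}{\eta\cL}+Q^\eta .
\]
Note that $\nu(q)=1$ for $q\in\cQ$. Fix a smooth even function $\Phi$, supported in $\frac12\leq|t|\leq3$, with $0\leq\Phi\leq1$ and $\Phi=1$ on $[1,2]$. By Lemma \ref{lem:positive},
\begin{align*}
\frac12\sum_{q\in\cQ}\E_q|P_w|^2&\leq\sum_{q\geq1}\nu(q)\Phi\Big(\frac qQ\Big)\Sigma(q)\\
&=D(w)\sum_{q\geq1}\nu(q)\Phi\Big(\frac qQ\Big)+\mathcal O,
\end{align*}
where $\mathcal O$ contains the terms with $\Delta\neq0$. Since $|\cQ|\sim Q/\cL$, it suffices to prove that
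\begin{equation}\label{eq:off}
\mathcal O\ll\|w\|^2Q^{3/4+9\eta+\varepsilon}.
\end{equation}

In $\mathcal O$ we expand $\nu(q)$ and replace $q$ by the complementary divisor $h=|\Delta|/q$. The conditions $d\mid q$ and $q\mid\Delta$ become $dh\mid\Delta$. Since $|\Delta|\leq Q^{3/2+2\eta}$, only $h\leq h_0:=2Q^{1/2+2\eta}$ occur. Thus
\begin{equation}\label{eq:switched}
\mathcal O=\sum_{d\leq Q^\eta}\rho_d\sum_{h\leq h_0}\ \sum_{\substack{m,n,m',n'\\ dh\mid\Delta}}c(m,n)\overline{c(m',n')}\,\Phi\Big(\frac{\Delta}{hQ}\Big).
\end{equation}
There is no need to exclude $\Delta=0$ here, because $\Phi(0)=0$.

Fix $d,h,m,m'$, and also the values of $g\mid m$ and $g'\mid m'$. Then $\Delta=\ell(n)-\ell'(n')$, where
\[
\ell(n)=\frac ng\cdot\frac{m'}{g'},\qquad\ell'(n')=\frac{n'}{g'}\cdot\frac mg
\]
are integers. Write $\Phi(t)=\int\widehat\Phi(\xi)e(\xi t)\,d\xi$. The sum over $n$ and $n'$ becomes
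\begin{equation}\label{eq:bilinear}
\int_{\mathbb R}\widehat\Phi(\xi)\sum_{b\ (\mathrm{mod}\ dh)}T_b(\xi)\overline{T_b'(\xi)}\,d\xi,
\end{equation}
where
\[
T_b(\xi)=\sum_{\substack{\gcd(m,n)=g\\ \ell(n)\equiv b\ (\mathrm{mod}\ dh)}}c(m,n)e(n\theta),\qquad\theta=\frac{\xi m'}{gg'hQ},
\]
and $T'_b$ is obtained by exchanging the primed and unprimed variables.

Let $k=dhm\leq hQ^{2\eta}$. The conditions on $n$ in $T_b$ depend only on $n$ modulo $k$. For each $b$ they are satisfied by at most $(m/g)\gcd(m'/g',dh)\leq Q^{2\eta}$ classes modulo $k$, and different values of $b$ give disjoint sets of classes. By the Cauchy--Schwarz inequality,
\[
\sum_{b\ (\mathrm{mod}\ dh)}|T_b(\xi)|^2\leq Q^{2\eta}\sum_{a\ (\mathrm{mod}\ k)}\Big|\sum_{n\equiv a\ (\mathrm{mod}\ k)}c(m,n)e(n\theta)\Big|^2 .
\]
Split the inner sum into $O(\cL)$ pieces by means of the weights $\omega(n/Y)$, with $Y\leq2Q^{3/2+\eta}$. For each piece $|\theta|Y\leq|\xi|h_0/h$. Lemma \ref{lem:AP} therefore applies with $T\asymp(1+|\xi|)h_0/h$, and it gives
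\begin{align*}
\sum_b|T_b(\xi)|^2&\ll\|w\|^2(1+|\xi|)^2Q^{2\eta+\varepsilon}(hQ^{2\eta})^{1/2}(h_0/h)^{3/2}\\
&\ll\|w\|^2(1+|\xi|)^2h^{-1}Q^{3/4+6\eta+\varepsilon}.
\end{align*}
The same bound holds for $T'_b$. Since $\widehat\Phi$ decays rapidly, \eqref{eq:bilinear} is $O(\|w\|^2h^{-1}Q^{3/4+6\eta+\varepsilon})$.

We insert this into \eqref{eq:switched}. The sum over $h$ contributes $O(\cL)$, the sum over $d$ contributes $O(Q^{\eta+\varepsilon})$, and there are $O(Q^{2\eta+\varepsilon})$ choices of $m,m',g,g'$. This proves \eqref{eq:off}.
\end{proof}

\section{The mollified first moment}\label{sec:first}

Define the absolute constant
\[
I_0=\int_{-\infty}^\infty\int_0^\infty\Big|\Big(\frac{\partial}{\partial x}+\frac{\partial}{\partial y}\Big)\big(H(x)H(y/3)\big)\Big|^2\,dx\,dy .
\]
The aim of this section is the following result.

\begin{prop}\label{prop:first}
Let $J\geq1$ be fixed. For all but $O(Q^{1-\delta_J/3})$ primes $q\in\cQ$,
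\[
|S_1(q)-1|\leq(2I_0/J)^{1/2}+o(1).
\]
\end{prop}

Let $\delta$ be one of $\delta_1,\dots,\delta_J$. Put
\[
K_\delta(y)=H\Big(\frac{y-1}{3\delta}\Big),\qquad
G_\delta^+(y)=\begin{cases}1,&y\leq1,\\ K_\delta(y),&y>1,\end{cases}\qquad
G_\delta^-=G_\delta^+-K_\delta .
\]
The function $G_\delta^+$ satisfies the hypotheses of Lemma \ref{lem:AFE} with $y_0=1+3\delta$ and $y_1=1+6\delta$. The function $G_\delta^-$ takes values in $[0,1]$ and vanishes for $y\geq1-3\delta$. Let
\[
\phi_\delta(x,y)=H(x/\delta)K_\delta(y),
\]
so that $M_\delta\overline{B_{K_\delta}}=\overline{P_{\phi_\delta}}$. Suppressing the argument $\chi$, we obtain from Lemma \ref{lem:AFE} the identity
\begin{equation}\label{eq:three}
L(\tfrac12,\pi\otimes\chi)M_\delta=A_{G_\delta^+}M_\delta+W\,M_\delta\overline{B_{G_\delta^-}}+W\,\overline{P_{\phi_\delta}} .
\end{equation}
Thus each piece of the mollifier is paired with its own approximate functional equation. We estimate the first two terms separately for each $\delta$. The third term is estimated only after averaging over $\delta$.

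\subsection{The main term}

We expand $A_{G_\delta^+}M_\delta$ and apply Lemma \ref{lem:orth}. The term $m=n=1$ contributes $V_q(1)(1+O(1/q))$. If $mn>1$, then at most $O(\log 2mn)$ primes divide $(mn)^2-1$. We also have $\sum_{q\in\cQ}1/q\ll1$. Using \eqref{eq:Vbounds} with $\sigma=\frac12+\varepsilon$, and then \eqref{eq:l1}, we find that
\begin{align*}
\sum_{q\in\cQ}&\big|\E_q[A_{G_\delta^+}M_\delta]-V_q(1)\big|\\
&\ll\sum_{m\leq Q^{2\delta}}\sum_{n\geq1}\frac{|\mu_\pi(m)\lambda(n)|}{\sqrt{mn}}\Big(\frac{Q^{2-3\delta}}{n}\Big)^{1/2+\varepsilon}\log2mn\ll Q^{1-\delta/2+\varepsilon}.
\end{align*}
Hence the summand on the left exceeds $1/\cL$ for at most $O(Q^{1-\delta/3})$ primes. For every other $q\in\cQ$, \eqref{eq:Vbounds} gives
\begin{equation}\label{eq:mainterm}
\E_q[A_{G_\delta^+}M_\delta]=1+O(1/\cL).
\end{equation}

\subsection{The short dual sum}

In the second term of \eqref{eq:three} we have $m\leq Q^{2\delta}$ and $n\leq Q^{1-3\delta}$, so $q\nmid mn$. By Lemma \ref{lem:orth} and \eqref{eq:l1}, every $q\in\cQ$ satisfies
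\begin{equation}\label{eq:dual}
\E_q\big[W M_\delta\overline{B_{G_\delta^-}}\,\big]\ll Q^{-1/2}\,Q^{\delta+\varepsilon}\,Q^{(1-3\delta)/2}=Q^{-\delta/2+\varepsilon}.
\end{equation}

\subsection{The critical range}

The average of the third term of \eqref{eq:three} over $\delta_1,\dots,\delta_J$ is $W\overline{P_{w_J}}$, where
\[
w_J=\frac1J\sum_{j=1}^J\phi_{\delta_j}.
\]
Let $\mathcal R_\delta$ be the rectangle $|x|\leq2\delta$, $|y-1|\leq6\delta$. The function $\phi_\delta$ is supported in $\mathcal R_\delta$ and equals $1$ on $\mathcal R_{\delta/2}$. Since $\delta_1=\eta/2$, the function $w_J$ belongs to $\mathcal W$ and vanishes for $y\geq1+3\eta$.

The gradient of $\phi_{\delta_j}$ vanishes outside $\mathcal R_{\delta_j}\setminus\mathcal R_{\delta_{j+1}}$, and these sets are pairwise disjoint. The substitution $(x,y)\mapsto(\delta x,1+\delta y)$ shows that $I(\phi_\delta)=I_0$ for each of our $\delta$. Therefore
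\[
I(w_J)=\frac1{J^2}\sum_{j=1}^JI(\phi_{\delta_j})=\frac{I_0}{J}.
\]

By Proposition \ref{prop:short}, all but $O(Q^{19/20}\cL)$ primes $q\in\cQ$ satisfy $\Sigma(q)\leq D(w_J)+1/\cL$. For these primes, the Cauchy--Schwarz inequality, Lemma \ref{lem:positive}, and Proposition \ref{prop:diagonal} give
\begin{equation}\label{eq:critical}
\big|\E_q[W\overline{P_{w_J}}]\big|^2\leq\E_q|P_{w_J}|^2\leq2\Sigma(q)\leq\frac{2I_0}{J}+o(1).
\end{equation}
Proposition \ref{prop:first} follows on averaging \eqref{eq:three} over $\delta_1,\dots,\delta_J$ and inserting \eqref{eq:mainterm}, \eqref{eq:dual}, and \eqref{eq:critical}.

\section{The mollified second moment}\label{sec:second}

We now bound $S_2(q)$ on average.

\begin{prop}\label{prop:second}
There is a constant $C_2$, depending only on $J$, such that for $Q\geq Q_0(\pi,J)$,
\[
\sum_{q\in\cQ}S_2(q)\leq C_2|\cQ| .
\]
\end{prop}

\begin{proof}
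The constants $C_3,C_4,C_5$ below depend at most on $J$. Let $v$ be smooth and supported in $[-1,\frac32+\eta]$, and put
\[
w(x,y)=\frac{v(y)}{J}\sum_{j=1}^JH(x/\delta_j).
\]
Then $w\in\mathcal W$ and $P_w=\overline MB_v$. Both $\|w\|^2$ and $I(w)$ are at most $\|v\|^2$ times a constant depending only on $J$. Since Propositions \ref{prop:diagonal} and \ref{prop:sieve} are uniform in $w$, they show that
\begin{equation}\label{eq:Bv}
\langle|B_vM|^2\rangle^{1/2}\leq C_3\|v\|
\end{equation}
for all such $v$, once $Q\geq Q_0(\pi,J)$.

Fix a function $G$ as in Lemma \ref{lem:AFE} with $y_0=\frac32$ and $y_1=\frac32+\frac\eta2$. Fix also a smooth function $\Psi$, supported in $[-1,\frac32+\eta]$, with $0\leq\Psi\leq1$ and $\Psi=1$ on $[0,\frac32+\frac\eta2]$. We have
\[
|L(\tfrac12,\pi\otimes\chi)|\leq|A_G(\chi)|+|B_G(\chi)|.
\]
Since $B_G=B_{G\Psi}$, the second term is covered by \eqref{eq:Bv}.

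To treat $A_G$ we must separate $q$ from $n$. By \eqref{eq:Vbounds} with $\sigma$ large, inserting the factor $\Psi(\log n/\cL)$ changes $A_G(\chi)$ by $O(Q^{-1})$. In \eqref{eq:V} we then take $s=(1+iu)/\cL$ with $u\in\mathbb R$. With $\Psi_u(y)=\Psi(y)e^{-(1+iu)y}$, this gives
\[
A_G(\chi)=\frac1{2\pi}\int_{\mathbb R}(Nq^3)^sX(s)G^\sharp(s)B_{\Psi_u}(\chi)\frac{du}{1+iu}+O(Q^{-1}).
\]
For large $Q$ we have $|(Nq^3)^s|\leq e^4$. We also have $|X(s)|\leq2+|u|$, because $|X(s)|\leq1+O(|s|)$ in the strip $0\leq\operatorname{Re}s\leq\frac13$. Furthermore,
\[
G^\sharp(s)=-\int G'(y)e^{-(1+iu)y}\,dy
\]
is a Schwartz function of $u$ which depends on neither $Q$ nor $\pi$. Hence
\[
|A_G(\chi)|\leq C_4\int_{\mathbb R}\frac{|B_{\Psi_u}(\chi)|}{(1+|u|)^{30}}\,du+O(Q^{-1}).
\]
The norm $\|\Psi_u\|$ is at most an absolute multiple of $(1+|u|)^{20}$, and $M(\chi)\ll Q^\eta$. Minkowski's inequality and \eqref{eq:Bv} therefore yield $\langle|A_GM|^2\rangle^{1/2}\leq C_5$ for large $Q$. This proves the proposition.
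\end{proof}

\section{Choosing the mollifier: proofs of Theorems \ref{thm:main} and \ref{thm:dist}}\label{sec:finish}

Let $J$ be the least integer with $J\geq32I_0$, and put $c=\delta_J/4$. Then $J$, $c$, and the constant $C_2$ of Proposition \ref{prop:second} are absolute. By Proposition \ref{prop:first}, for large $Q$ there is a set $\mathcal E\subset\cQ$ with $|\mathcal E|\leq Q^{1-c}$ such that
\[
|S_1(q)|\geq\tfrac34-o(1)\qquad(q\in\cQ\setminus\mathcal E).
\]

The mollifier has length less than $q$. By orthogonality and Lemma \ref{lem:RS}(3),
\[
\E_q|M|^2\leq2\sum_{m\leq Q}\frac{|\mu_\pi(m)|^2}{m}\ll\cL .
\]
The characters with $|L(\frac12,\pi\otimes\chi)|<1/\log q$ therefore contribute $O(\cL^{-1/2})$ to $S_1(q)$. Applying the Cauchy--Schwarz inequality to the remaining characters, we obtain for large $Q$
\[
\frac14\leq\frac{2\cN(q)}{q-1}\,S_2(q)\leq\frac{4\cN(q)}{q}\,S_2(q)\qquad(q\in\cQ\setminus\mathcal E).
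\]

Suppose that $q\in\cQ\setminus\mathcal E$ and $\cN(q)\leq tq$. Then $16tS_2(q)\geq1$. Summing this inequality and applying Proposition \ref{prop:second}, we conclude that
\begin{equation}\label{eq:final}
\#\{q\in\cQ:\ \cN(q)\leq tq\}\leq16C_2t|\cQ|+Q^{1-c}.
\end{equation}
Since $|\cQ|\sim Q/\log Q$, this proves Theorem \ref{thm:dist}.

Finally, take $t=1/(64C_2)$ in \eqref{eq:final}. For large $Q$, at least half of the primes in $\cQ$ then satisfy $\cN(q)>tq$. Hence
\[
\sum_{q\in\cQ}\cN(q)\geq\frac{tQ|\cQ|}{2}\geq\frac t4\sum_{q\in\cQ}q,
\]
which is Theorem \ref{thm:main} with $c_0=t/4$.

\end{document}
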